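\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb,dsfont}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\one}{\mathds{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\renewcommand{\hat}{\widehat}
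\renewcommand{\tilde}{\widetilde}
\newcommand{\dk}{\frac{dk}{(2\pi)^3}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\eGP}{{\rm eGP}}
\DeclareMathOperator{\Tr}{Tr}

\title[Quantum droplets beyond the collapse threshold]{Quantum droplets beyond the collapse threshold of 3D Bose mixtures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a mixture of two Bose gases in $\R^3$, in which like particles repel and unlike particles attract each other. The scattering lengths lie slightly beyond the threshold $a_{12}=-\sqrt{a_{11}a_{22}}$, so that Gross-Pitaevskii theory predicts a collapse. We prove that the many-body system forms a self-bound droplet instead, as predicted by Petrov (\textit{Phys. Rev. Lett.}, 2015, vol.~115, 155302). First we show that the ground state energy is given, uniformly in the particle number, by the extended Gross-Pitaevskii functional, in which the Lee-Huang-Yang term balances the attraction. Then we show that finite droplets are completely condensed on the minimizers of this functional, and that large droplets are liquids at Petrov's saturation density. The potentials are scaled so that two Born terms determine the scattering lengths. Their range may be much shorter than the distance between particles.
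\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

According to Gross-Pitaevskii theory, a Bose-Einstein condensate collapses when the attraction between its atoms is too strong. The approach to this instability is well understood in two dimensions. Guo and Seiringer~\cite{GuoSei} found the blow-up profile of the minimizers. Lewin, Nam and Rougerie~\cite{LNR} included rotation, and proved that the many-body ground state follows the same profile if the critical coupling is approached slowly from below. See~\cite{GuoLuoYan,DinNguRou,NamRou,JunVis} for later progress below the threshold. It was asked in~\cite{LNR} what the many-body system does once the threshold is reached. Quantum fluctuations can then no longer be neglected. For point interactions in the plane they lead to an exponentially large binding energy, whose rate was recently found by Frank and Seiringer~\cite{FraSei}.

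In three dimensions, any net attraction makes the Gross-Pitaevskii energy unbounded from below. Petrov~\cite{Petrov} predicted that fluctuations can stop this collapse in a mixture of two species. Attraction and repulsion may be tuned there so that they almost cancel in the Gross-Pitaevskii energy, while they add up in the Lee-Huang-Yang correction~\cite{LHY}. The latter is positive and grows like the power $5/2$ of the density. The outcome should be a very dilute liquid which holds together without a trap. Such \emph{quantum droplets} were observed in 2018~\cite{Cabrera,Semeghini}, and the \emph{extended Gross-Pitaevskii functional} is their standard model. Its formal derivation expands around an unstable state, and discards a branch of the Bogoliubov spectrum which is imaginary at small momenta. This step has been debated in the physics literature~\cite{HuLiu}.

The known proofs of the Lee-Huang-Yang formula concern repulsive gases. It was obtained for scaled potentials by Giuliani and Seiringer~\cite{GiuSei} and by Brietzke and Solovej~\cite{BriSol}. For a fixed potential the upper bound is due to Yau and Yin~\cite{YauYin} and the lower bound to Fournais and Solovej~\cite{FouSol}. Repulsive mixtures are studied in~\cite{MicNamOlg,Olivieri}. In all these works the fluctuations give a correction to a stable leading order. The closest result in which they determine the shape of a bound system is Dyson's formula for the charged Bose gas, proved in~\cite{LieSol04,Solovej}.

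In this paper we derive the extended Gross-Pitaevskii functional from the many-body Hamiltonian of a three-dimensional mixture. To our knowledge, this is the first proof that the Lee-Huang-Yang energy arrests the collapse in $\R^3$. There is no trap, no box and no constraint on the density. Our first result gives the ground state energy for all particle numbers at once, including the thermodynamic limit. Our second result describes the low energy states. As in~\cite{LNR,GiuSei,BriSol}, the potentials are scaled. The admissible ranges are those which~\cite{BriSol} covers for the repulsive gas, and they include a dilute regime.

Section~\ref{sec:results} introduces the model and states the two theorems. Section~\ref{sec:local} contains the main estimate, from which the theorems are deduced in Sections~\ref{sec:energy} and~\ref{sec:states}. The facts we need about the effective functional are proved in Appendix~\ref{app}.

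\section{Models and main results}\label{sec:results}

\subsection{Energy of the droplet}

We consider two species of bosons of mass $1/2$, with scattering lengths $a_{11},a_{22}>0>a_{12}$. Their Gross-Pitaevskii energy is
\begin{equation}\label{eq:GP}
\sum_{\sigma=1}^2\int_{\R^3}|\nabla u_\sigma|^2+4\pi\sum_{\sigma,\sigma'=1}^2a_{\sigma\sigma'}\int_{\R^3}|u_\sigma|^2|u_{\sigma'}|^2 .
\end{equation}
At fixed positive masses, it is unbounded from below as soon as
$$\delta:=\frac{|a_{12}|}{\sqrt{a_{11}a_{22}}}-1>0.$$
We study the limit $\delta\to0^+$ at a fixed ratio $a_{11}/a_{22}=q^4$, with $q>0$. The unit of length is chosen so that
\begin{equation}\label{eq:scatt}
a_{11}=q^2\delta,\qquad a_{22}=q^{-2}\delta,\qquad a_{12}=-(1+\delta)\delta .
\end{equation}
The interaction in~\eqref{eq:GP} is then negative only where the two species are present in proportions close to
$$\nu_1=\frac1{1+q^2},\qquad \nu_2=\frac{q^2}{1+q^2}.$$

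The Hamiltonian for $N_1$ particles of the first species and $N_2$ of the second is
\begin{equation}\label{eq:H}
H=\sum_{j}-\Delta_{x_j}+\sum_{i<j}g_{\sigma_i\sigma_j}\,w_R(x_i-x_j)
\end{equation}
on $L^2_{\rm sym}(\R^{3N_1})\otimes L^2_{\rm sym}(\R^{3N_2})$, where $\sigma_j$ is the species of particle $j$. We take
$$w_R(x)=R^{-3}w(x/R),\qquad R=\delta^\beta,$$
with $0<\beta<1$ and
\begin{equation}\label{eq:w}
w=\phi*\phi,\qquad 0\leq\phi\in C_c^\infty(\{|x|<1\})\ \text{radial},\qquad \int_{\R^3}\phi=1 .
\end{equation}
The coupling $g_{\sigma\sigma'}$ is the unique number of order $\delta$ for which $g_{\sigma\sigma'}w_R$ has scattering length $a_{\sigma\sigma'}$, see~\eqref{eq:Born} below. Thus the potential is nonnegative between like particles and nonpositive between unlike particles. We denote by $E_\delta(N_1,N_2)$ the bottom of the spectrum of $H$, and set
$$E^{\rm Q}_\delta(N):=E_\delta\big(\lfloor\nu_1N\rfloor,\lfloor\nu_2N\rfloor\big).$$
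Clusters can be placed far apart, so these energies are subadditive, nonpositive and nonincreasing in the particle numbers.

In Petrov's theory the droplet has total density $\delta^{-1}|u(\sqrt\delta x)|^2$ and energy $\delta^{-3/2}\cE^\eGP(u)$, where
\begin{equation}\label{eq:eGP}
\cE^\eGP(u)=\int_{\R^3}\Big(|\nabla u|^2-b|u|^4+\kappa|u|^5\Big),\qquad b=8\pi\nu_1\nu_2,\quad \kappa=\frac{512\sqrt\pi}{15}.
\end{equation}
The last term is the Lee-Huang-Yang energy. We define
$$\boxed{E^\eGP(m):=\inf\Big\{\cE^\eGP(u):\ u\in H^1(\R^3),\ \|u\|_{L^2}^2=m\Big\}.}$$
There is a critical mass $0<m_*<\infty$ such that $E^\eGP(m)=0$ for $m\leq m_*$ and $E^\eGP(m)<0$ for $m>m_*$. In the latter case the set $\cM_m$ of nonnegative minimizers is not empty. As $m\to\infty$, the ratio $E^\eGP(m)/m$ decreases to
$$e_\infty:=\min_{r\geq0}\big(\kappa r^{3/2}-br\big)=-\frac{4b^3}{27\kappa^2},\qquad\text{attained at}\quad r_\infty=\Big(\frac{2b}{3\kappa}\Big)^2 .$$
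These facts are recalled in Appendix~\ref{app}. We refer to~\cite{LewRot} for much more on such functionals.

\begin{theorem}[\textbf{Energy of the quantum droplet}]\label{thm:energy}\mbox{}\\
Let $q>0$ and $0<\beta<2/5$, and assume~\eqref{eq:scatt} and~\eqref{eq:w}. For $\delta$ small enough we have
\begin{equation}\label{eq:stability}
E_\delta(N_1,N_2)\geq-C\delta\,(N_1+N_2)\qquad\text{for all }N_1,N_2,
\end{equation}
with $C$ independent of $\delta$. Moreover,
\begin{equation}\label{eq:main}
\boxed{\lim_{\delta\to0}\ \sup_{N\geq1}\left|\frac{E^{\rm Q}_\delta(N)}{\delta N}-\frac{E^\eGP(\delta^{5/2}N)}{\delta^{5/2}N}\right|=0.}
\end{equation}
In particular, the energy per particle in the thermodynamic limit is
\begin{equation}\label{eq:bulk}
\boxed{\lim_{N\to\infty}\frac{E^{\rm Q}_\delta(N)}{N}=\delta\big(e_\infty+o(1)\big)\qquad\text{as }\delta\to0.}
\end{equation}
\end{theorem}

For $a_{11}=a_{22}$, and in an arbitrary unit of length, the energy $\delta e_\infty$ and the density $r_\infty/\delta$ are equal to
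$$-\frac{25\pi^2}{24576}\,\frac{|a_{11}+a_{12}|^3}{a_{11}^5}\qquad\text{and}\qquad\frac{25\pi}{16384}\,\frac{(a_{11}+a_{12})^2}{a_{11}^5}.$$
These are the values which follow from~\cite{Petrov}.

\begin{remark}\mbox{}\\
(i) In the droplet the scattering lengths are of order $\delta$, the distance between particles is of order $\delta^{1/3}$, and the healing length of the relative density is of order one. The radius is at least of order $\delta^{-1/2}$. The gas parameter $\rho a^3\propto\delta^2$ is always small. The interactions are dilute, in the sense that $\rho R^3\to0$, when $\beta>1/3$. The condition $\beta<2/5$ amounts to $R/a\gg(\rho a^3)^{-3/10}$, as in~\cite{BriSol}.

\smallskip\noindent
(ii) The binding is due to correlations. The matrix $(g_{\sigma\sigma'})$ is positive definite by~\eqref{eq:couplings} below, so the Hartree functional predicts that the gas spreads out, whereas~\eqref{eq:GP} predicts that it collapses.

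\smallskip\noindent
(iii) We do not treat unscaled potentials ($\beta=1$) or unequal masses. Below the critical mass, \eqref{eq:main} says that the binding energy is $o(\delta N)$. We do not prove that it vanishes exactly.\hfill$\diamond$
\end{remark}

\subsection{Condensation and profile of the droplet}

Since $H$ commutes with translations, it has no ground state, and we work with approximate ones. We write $\gamma_\Psi^{(k_1,k_2)}$ for the reduced density matrix, of trace one, of $k_1$ particles of the first species and $k_2$ of the second.

\begin{theorem}[\textbf{Condensation and saturation}]\label{thm:states}\mbox{}\\
Under the assumptions of Theorem~\ref{thm:energy}, let $\delta\to0$ and $N\to\infty$ with $\delta^{5/2}N\to m\in(m_*,\infty]$. Let $\Psi=\Psi_\delta$ be normalized states with $N_\sigma=\lfloor\nu_\sigma N\rfloor$ and
$$\langle\Psi,H\Psi\rangle=E^{\rm Q}_\delta(N)+o(\delta N).$$

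\noindent{\rm (i)} If $m<\infty$, there are probability measures $\mu_\delta$ on $\cM_m$ such that
\begin{equation}\label{eq:BEC}
\boxed{\lim_{\delta\to0}\Tr\left|\gamma_\Psi^{(k_1,k_2)}-\int_{\cM_m}|u_\delta^{\otimes k}\rangle\langle u_\delta^{\otimes k}|\,d\mu_\delta(u)\right|=0}
\end{equation}
for all $k_1,k_2$. Here $k=k_1+k_2$ and $u_\delta(x)=m^{-1/2}\delta^{3/4}u(\sqrt\delta x)$.

\smallskip
\noindent{\rm (ii)} If $m=\infty$, let $n(z)$ be the number of particles in the unit cube centered at $z$. Then, for every $\eps>0$,
\begin{equation}\label{eq:saturation}
\boxed{\lim_{\delta\to0}\frac1N\Big\langle\Psi,\int_{\R^3}n(z)\,\one\big(|\delta n(z)-r_\infty|>\eps\big)\,dz\ \Psi\Big\rangle=0.}
\end{equation}
\end{theorem}

By (i), both species condense in the same localized wave function. The measure $\mu_\delta$ cannot be dispensed with, because the position of the droplet is arbitrary. By (ii), almost every particle of a large droplet is surrounded by the same density, however fast $N$ grows.

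The difficulty lies in the lower bound. It has to hold at all densities, since a collapsed state must be excluded. It also has to resolve the cancellation of terms which exceed the answer by a factor $R^{-1}$. We write the main part of the interaction as a superposition of rank-one interactions between wave packets. Each packet receives its own share of the kinetic energy, and its own box, whose size depends on the frequency. For a single packet, completing one square gives the Bogoliubov energy at any density, with no a priori information on condensation (Lemma~\ref{lem:mode}). No expansion around a homogeneous state is made in the unstable channel, so imaginary frequencies never appear.

Several ingredients are borrowed. Sliding boxes go back to~\cite{ConLieYau}. Bogoliubov lower bounds by completion of a square, and the separation of low and high momenta in the kinetic energy, are used in~\cite{LieSol01,LieSol04}. Cubic terms are absorbed in such squares in~\cite{FouSol}. Our packets come from Calder\'on's formula~\cite{Calderon}. To reach the one-body functional we measure a small fraction of the particles, an idea from information-theoretic de Finetti theorems~\cite{BraHar,NamRou}. The trial state is the one of Solovej~\cite{Solovej}.

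\section{A lower bound in terms of the local densities}\label{sec:local}

From now on $\beta<2/5$ and $\delta$ is small. Positive constants $c,C$ depend only on $q$, $\beta$ and $\phi$. The symbol $o(1)$ refers to $\delta\to0$ and is uniform in the particle numbers. We write $\hat f(k)=\int f(x)e^{-ik\cdot x}dx$, $p=-i\nabla$, and
$$\omega(k)=\hat w(Rk)=\hat\phi(Rk)^2\in[0,1],\qquad J=\int_{\R^3}\frac{\omega(k)^2}{k^2}\dk .$$
Note that $J$ is a positive constant times $R^{-1}$.

The scattering length $a$ of a potential $V$ is given by $8\pi a=\int Vf$, where $f=1-\frac12(-\Delta)^{-1}Vf$. For $V=\lambda w_R$ with $|\lambda|\leq cR$, this equation is solved in $L^\infty$ by iteration. Hence $a/R$ is an analytic function of $\lambda/R$, and
\begin{equation}\label{eq:Born}
8\pi a=\lambda-\tfrac12J\lambda^2+O(|\lambda|^3R^{-2}).
\end{equation}
We give particle $j$ the charge $q_j=q$ if $\sigma_j=1$ and $q_j=-1/q$ if $\sigma_j=2$, and we set $g=8\pi\delta$. Inverting~\eqref{eq:Born} and using $\delta R^{-2}\to0$, we find
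\begin{equation}\label{eq:couplings}
\begin{gathered}
g_{\sigma_i\sigma_j}=g\,q_iq_j+h_{\sigma_i\sigma_j},\\
h_{\sigma_i\sigma_j}=\tfrac12g^2J\,q_i^2q_j^2-8\pi\delta^2\,\one(\sigma_i\neq\sigma_j)+o(\delta^2).
\end{gathered}
\end{equation}
In particular $c\delta^2/R\leq h_{\sigma\sigma'}\leq C\delta^2/R$. For $r_1,r_2\geq0$ we write $\bar r=q^2r_1+q^{-2}r_2$. Then $4r_1r_2\leq\bar r^2$ and
\begin{equation}\label{eq:hform}
\frac1{2\delta^2}\sum_{\sigma,\sigma'}h_{\sigma\sigma'}r_\sigma r_{\sigma'}=\big(16\pi^2J+o(1)\big)\bar r^2-8\pi r_1r_2 .
\end{equation}

We define a truncated energy density by
$$\bar e(r_1,r_2)=\kappa\bar r^{5/2}-8\pi r_1r_2\qquad\text{for }\bar r\leq1,$$
extended to $\bar r\geq1$ as a homogeneous function of degree one. It is positive for $\bar r\geq1$ because $\kappa>2\pi$. It is Lipschitz, with
\begin{equation}\label{eq:Lip}
\bar e(0,0)=0,\qquad|\nabla\bar e(r_1,r_2)|\leq C\min(1,r_1+r_2).
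\end{equation}

Let $B(z,\ell)$ be the cube of side $\ell$ centered at $z$. The rescaled empirical densities are the multiplication operators
$$r_{\sigma,\ell}(z)=\delta\ell^{-3}\,\#\{j:\ \sigma_j=\sigma,\ x_j\in B(z,\ell)\}.$$
Finally we set
$$L=(\log\delta)^2,\qquad \ell_*=L^2\sqrt R .$$
The assumption $\beta<2/5$ is used in the form
\begin{equation}\label{eq:small}
L^n\,\delta R^{-5/2}\to0\qquad\text{for every }n.
\end{equation}

\begin{proposition}[\textbf{Local density bound}]\label{prop:local}\mbox{}\\
There is a real Schwartz function $\zeta$ with $\int\zeta=1$ such that, with $\zeta_L=L^{-3}\zeta(\cdot/L)$ and whenever $N_1+N_2\leq N$,
\begin{multline}\label{eq:local}
H\geq(1-o(1))\sum_j\min(p_j^2,L^{-4})+\int_{\R^3}\bar e\big(r_{1,\ell_*}(z),r_{2,\ell_*}(z)\big)\,dz\\
+\delta\Big\|\sum_jq_j\,\zeta_L(\cdot-x_j)\Big\|_{L^2}^2-o(\delta N).
\end{multline}
\end{proposition}

By~\eqref{eq:Lip}, this implies~\eqref{eq:stability}. The rest of the section is the proof of the proposition.

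\subsubsection*{\bfseries Step 1. Two estimates in a cube.}
For a cube $B$ we set
$$P_B=\frac{|\one_B\rangle\langle\one_B|}{|B|},\qquad Q_B=\one_B-P_B,\qquad n_B^+=\sum_j(Q_B)_j,\qquad y_B=\frac g{|B|}\sum_jq_j^2\,\one_B(x_j).$$
Thus $y_{B(z,\ell)}=8\pi\bar r_\ell(z)$. Integrating over the position of the cube gives a Fourier multiplier:
\begin{equation}\label{eq:slide}
\ell^{-3}\int_{\R^3}Q_{B(z,\ell)}\,dz=1-\ell^{-6}\big|\hat{\one_{B(0,\ell)}}(p)\big|^2\leq\min(1,\ell^2p^2).
\end{equation}

For $x>0$, $y\geq0$ and $0<\eps\leq1$ we introduce
\begin{gather*}
\cB(x,y)=\tfrac12\Big(x+y-\sqrt{x^2+2xy}\Big),\qquad \cL(x,y)=\frac{y^2}{4x}-\cB(x,y),\\
\cB_\eps(x,y)=\cB(x,y)+\frac{\eps y^3}{(x+y)^2}.
\end{gather*}
With $t=y/x$ and $\alpha_1=(1+\sqrt{1+2t})^{-1}$ we have
$$\alpha_1+t\alpha_1^2=\tfrac12,\qquad\cB=yt\alpha_1^2,\qquad \cL=\frac{y^2}x\Big(\frac14-\alpha_1^2\Big).$$
Hence $\cL/y^2$ is increasing in $y$, and
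\begin{equation}\label{eq:BL}
\cL\geq\frac{c\,y^3}{x(x+y)},\qquad \cB_\eps\leq\frac{y^2}{4x}-(1-C\eps)\cL,\qquad\cB_\eps\leq\frac32y .
\end{equation}
Both terms of $\cB_\eps$ are convex in $y$. We also recall the Lee-Huang-Yang integral
\begin{equation}\label{eq:LHY}
\int_{\R^3}\cL(k^2,8\pi r)\dk=\kappa r^{5/2}.
\end{equation}

\begin{lemma}[\textbf{Bogoliubov bound for one mode}]\label{lem:mode}\mbox{}\\
Let $f$ be real, bounded and supported in $B$, with $\int f=0$. For all $\tau>0$ and $0<\eps\leq1$,
\begin{multline}\label{eq:mode}
\tau\sum_j\big(|f\rangle\langle f|\big)_j+g\sum_{i<j}q_iq_jf(x_i)f(x_j)\\
\geq-\|f\|_{L^2}^2\,\cB_\eps(\tau,y_B)-Cg\|f\|_{L^\infty}^2\Big(\frac{n_B^+}\eps+\frac{y_B}\tau\Big).
\end{multline}
\end{lemma}

\begin{proof}
All the operators commute with every $\one_B(x_j)$. We may thus fix the set of particles which are in $B$ and work in $L^2(B^n)$, where $y=y_B$ is a number. We drop the index $B$. Since $PfP=0$, multiplication by $f$ splits as
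$$f=X+A,\qquad X=S+S^*,\quad S=fP,\quad A=QfQ .$$
Let $t=y/\tau$ and $M=\tau|B|/g$, so that $\sum_jq_j^2=tM$ and $gMSS^*=\tau|f\rangle\langle f|$. With $\alpha_1$ as above and $\alpha_2=(1+2t)^{-1/2}$, we define
$$K=\alpha_1X+\alpha_2A,\qquad Y=\sum_jq_jK_j,\qquad Y_i=q_i(Y-q_iK_i).$$
We have $\|K\|\leq2\alpha_2\|f\|_{L^\infty}$, hence
\begin{equation}\label{eq:Knorm}
t\|K\|^2\leq4\min(1,t)\|f\|_{L^\infty}^2 .
\end{equation}
The operator $Y_i$ does not act on particle $i$. Therefore
\begin{align}
0&\leq\frac1M\sum_i(MS_i+P_iY_i)(MS_i^*+P_iY_i)\nonumber\\
&\leq M\sum_iS_iS_i^*+\sum_{i\neq j}q_iq_jX_iK_j+\frac1M\sum_iY_i^2 .\label{eq:square}
\end{align}

With $Y'=\sum_jq_j^3K_j$, the last sum is
$$\sum_iY_i^2=tMY^2-YY'-Y'Y+\sum_jq_j^4K_j^2 .$$
We claim that $Y^2$ and $Y'^2$ are bounded by $Cn\|K\|^2(n^++1)$. Indeed, $K=KQ+QKP$. The Cauchy-Schwarz inequality bounds both $\|\sum_jq_j(KQ)_j\psi\|^2$ and $\|\sum_jq_j(PKQ)_j\psi\|^2$ by $Cn\|K\|^2\langle\psi,n^+\psi\rangle$. Passing from $\sum_jq_j(PKQ)_j$ to its adjoint costs a commutator of norm at most $Cn\|K\|^2$. The same argument applies to $Y'$. As $n\leq CtM$, we obtain from~\eqref{eq:Knorm}
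$$\frac1M\sum_iY_i^2\leq t\sum_{i\neq j}q_iq_jK_iK_j+t\sum_jq_j^2K_j^2+C\|f\|_{L^\infty}^2(n^++t).$$
By~\eqref{eq:square}, the left side of~\eqref{eq:mode}, divided by $g$, is at least
\begin{equation}\label{eq:remainder}
\sum_{i\neq j}q_iq_j\Big(\tfrac12f_if_j-X_iK_j-tK_iK_j\Big)-t\sum_jq_j^2K_j^2-C\|f\|_{L^\infty}^2(n^++t).
\end{equation}
The relations $\alpha_1+t\alpha_1^2=\frac12$ and $\alpha_2(1+2t\alpha_1)=1$ cancel all the terms of the first sum which contain $X$. What is left of this sum is
$$\frac{\alpha_2^2}2\sum_{i\neq j}q_iq_jA_iA_j\geq-\frac12\sum_jq_j^2A_j^2\geq-C\|f\|_{L^\infty}^2n^+ .$$

It remains to bound $tK^2$. From $KP=\alpha_1fP$ we get $PK^2P=\alpha_1^2|B|^{-1}\|f\|_{L^2}^2P$. Since $2t\alpha_1\alpha_2\leq t/(1+t)$, we also get
$$t\|QK^2P\|\leq\frac t{1+t}\,|B|^{-1/2}\|f\|_{L^2}\|f\|_{L^\infty}.$$
Consequently
$$tK^2\leq\Big(t\alpha_1^2+\frac{\eps t^2}{(1+t)^2}\Big)\frac{\|f\|_{L^2}^2}{|B|}+\frac C\eps\|f\|_{L^\infty}^2Q .$$
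The expression in parentheses, multiplied by $y$, is $\cB_\eps(\tau,y)$. Inserting this bound in~\eqref{eq:remainder} proves the lemma.
\end{proof}

\begin{lemma}[\textbf{Averaging}]\label{lem:average}\mbox{}\\
Let $F$ be a real function on $B^n$ which changes by at most $c_F$ when one variable is changed. Let $\overline F$ be its average. For every $\cG\geq2c_F$,
$$F+\cG\,n_B^+\geq\overline F-\frac{2c_F^2}{\cG}\,n\qquad\text{on }L^2(B^n).$$
\end{lemma}

\begin{proof}
Let $F_j$ be the average of $F$ over $x_{j+1},\dots,x_n$, and let $D_j=F_j-F_{j-1}$. Then $F=\overline F+\sum_jD_j$, with $|D_j|\leq c_F$ and $P_jD_jP_j=0$. By the Cauchy-Schwarz inequality, $D_j\geq-2c_F^2/\cG-(c_F+\cG/2)Q_j$.
\end{proof}

\subsubsection*{\bfseries Step 2. Decomposition into wave packets.}
Fix real radial functions $\psi\in C_c^\infty(\{|x|<1\})$ and $\chi\in C_c^\infty(\{|x|<1/4\})$ such that
$$\int\psi=0,\qquad\int_0^\infty\hat\psi(sp)^2\,\frac{ds}s=1\quad(p\neq0),\qquad\int\chi^2=1 .$$
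Define $\phi_s$ by $\hat\phi_s(p)=\hat\phi(Rp)\hat\psi(sp)$. It has integral zero and is supported in $\{|x|\leq R+s\}$. Furthermore,
\begin{equation}\label{eq:Calderon}
w_R=\int_0^\infty\phi_s*\phi_s\,\frac{ds}s,\qquad\|\phi_s\|_{L^2}^2\leq C\min(s^{-3},s^2R^{-5}).
\end{equation}

The part $s>L$ of this integral is a potential whose value at the origin is $O(L^{-3})$. Its Fourier transform is nonnegative, and at least $1/4$ for $|p|\leq c/L$. We take $\zeta$ even, with $0\leq\hat\zeta\leq1=\hat\zeta(0)$ and $\hat\zeta$ supported in $\{|p|\leq c\}$. Adding and subtracting the terms $i=j$, we see that this part contributes to $g\sum_{i<j}q_iq_jw_R(x_i-x_j)$ at least
\begin{equation}\label{eq:IR}
\delta\Big\|\sum_jq_j\zeta_L(\cdot-x_j)\Big\|_{L^2}^2-CL^{-3}\delta N .
\end{equation}

For $s\leq L$ we use cubes of side $\ell_s=\ell_*\lceil\sqrt{s/R}\,\rceil$, so that
\begin{equation}\label{eq:ells}
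L^2\sqrt{\max(s,R)}\leq\ell_s\leq2L^2\sqrt{\max(s,R)} .
\end{equation}
Let $\chi_\ell=\ell^{-3/2}\chi(\cdot/\ell)$, and let $G_s=(2\pi)^{-3}\hat{\chi_{\ell_s}}^{\,2}$. This is an even probability density, which decays rapidly on the scale $1/\ell_s$. For $k\in\R^3$ and $\theta\in[0,2\pi)$, the packets and their kinetic weights are
$$f_{s,k,\theta}=\phi_s*\Big(\sqrt2\,\chi_{\ell_s}(x)\cos(k\cdot x+\theta)\Big),\qquad \tau_s(k)=\Big(1-\frac s{L^2}\Big)\frac{k^2}{\omega(k)+R/L}.$$
Each packet has integral zero and is supported in $B(0,\ell_s)$. For every even function $F\geq0$,
\begin{equation}\label{eq:frame}
\iint F(k)\,|\hat f_{s,k,\theta}(p)|^2\,\frac{d\theta}{2\pi}\dk=\hat\phi_s(p)^2\,(F*G_s)(p).
\end{equation}
The bound $\|f\|_{L^\infty}\leq\|\hat f\|_{L^1}$ and the Cauchy-Schwarz inequality give
$$\|f_{s,k,\theta}\|_{L^\infty}^2\leq C\ell_s^{-3}\big(\hat\phi_s^{\,2}*\tilde G_s\big)(k),\qquad\tilde G_s=\ell_s^3|\hat\chi(\ell_s\cdot)| .$$
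Since $\tilde G_s*|\cdot|^{-2}\leq C|\cdot|^{-2}$ and $\tau_s(k)\geq ck^2$, it follows that
\begin{equation}\label{eq:sup}
\int\|f_{s,k,\theta}\|_{L^\infty}^2\,dk\leq\frac C{\ell_s^3}\|\phi_s\|_{L^2}^2,\qquad\int\frac{\|f_{s,k,\theta}\|_{L^\infty}^2}{\tau_s(k)}\,dk\leq\frac C{\ell_*^3}\int\frac{\hat\phi_s(p)^2}{p^2}\,dp .
\end{equation}

We apply Lemma~\ref{lem:mode} to $f_{s,k,\theta}(\cdot-z)$ in $B(z,\ell_s)$, with $\tau=\tau_s(k)$ and $\eps=1/L$. Then we integrate against $dz\,\frac{d\theta}{2\pi}\dk\frac{ds}s$ over $s\leq L$. Recall that $\int|f(\cdot-z)\rangle\langle f(\cdot-z)|\,dz=|\hat f(p)|^2$. By~\eqref{eq:frame}, the interactions add up to the part $s\leq L$ of~\eqref{eq:Calderon}. The kinetic terms add up to $\sum_jT_1(p_j)$, where
$$T_1(p)=\int_0^L\hat\phi_s(p)^2(\tau_s*G_s)(p)\,\frac{ds}s .$$
By~\eqref{eq:slide} and~\eqref{eq:sup}, the errors containing $n_B^+$ are bounded by $\sum_jT_2(p_j)$, where
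$$T_2(p)=CL\delta\int_0^L\|\phi_s\|_{L^2}^2\min(1,\ell_s^2p^2)\,\frac{ds}s .$$
The errors containing $y_B/\tau$ are bounded by $C\delta^2N\ell_*^{-3}R^{-1}$, which is $o(\delta N)$ by~\eqref{eq:small}.

In the main term we may replace $\bar r_{\ell_s}$ by $\bar r_{\ell_*}$. This follows from Jensen's inequality, because $\cB_\eps$ is convex in $y$ and $B(z,\ell_s)$ is tiled by cubes of side $\ell_*$. For functions $F=F_s(k)$ we use the notation
$$\av F=\int_0^L\int_{\R^3}\hat\phi_s(p)^2(F_s*G_s)(p)\,\frac{dp}{(2\pi)^3}\,\frac{ds}s,$$
and we put $\cU(r)=\av{\cB_{1/L}(\tau,8\pi r)}$. Including~\eqref{eq:IR}, we have shown that
\begin{multline}\label{eq:charge}
\sum_j(T_1+T_2)(p_j)+g\sum_{i<j}q_iq_jw_R(x_i-x_j)\\
\geq\delta\Big\|\sum_jq_j\zeta_L(\cdot-x_j)\Big\|_{L^2}^2-\int_{\R^3}\cU\big(\bar r_{\ell_*}(z)\big)\,dz-o(\delta N).
\end{multline}

\subsubsection*{\bfseries Step 3. The Lee-Huang-Yang term.}
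Let $\Lambda(r)=\av{\cL(\tau,8\pi r)}$. From~\eqref{eq:BL} and $\av1\leq w_R(0)$ we get
\begin{equation}\label{eq:U}
\cU(r)\leq16\pi^2\av{1/\tau}\,r^2-(1-C/L)\Lambda(r),\qquad\cU(r)\leq CR^{-3}r .
\end{equation}

\begin{lemma}[\textbf{Sum over the packets}]\label{lem:sum}\mbox{}\\
We have $\av{1/\tau}\leq J+o(1)$ and, uniformly in $r\geq0$,
\begin{equation}\label{eq:Lambda}
\Lambda(r)\geq\Big(\kappa\sqrt{\min(r,1)}-o(1)\Big)r^2,\qquad\Lambda(r)\geq cRr^2\min(r,R^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
Let $F(k)=(\omega(k)+R/L)/k^2$. Its second derivatives are bounded by $C(R^2|k|^{-2}+|k|^{-4})$. We claim that
$$(F*G_s)(p)\leq\frac{\omega(p)+CR/L}{p^2}+\frac C{\ell_s^2|p|^4}.$$
If $\ell_s|p|\leq1$, this holds because the left side is at most $C\ell_s^2$. Otherwise we expand $F(p+\xi)$ to second order for $|\xi|\leq|p|/2$. The linear term integrates to zero, and $R^2\ell_s^{-2}\leq R/L$. The region $|\xi|>|p|/2$ contributes at most $C\ell_s^{-2}|p|^{-4}$, by the decay of $G_s$. This proves the claim.

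We have $\int\hat\phi_s^{\,2}|p|^{-2}dp\leq C/\max(s,R)$ and $\int\hat\phi_s^{\,2}|p|^{-4}dp\leq Cs$. Since $1/\tau_s\leq(1+2s/L^2)F$, we conclude that
$$\av{1/\tau}\leq J+\frac CL+\frac C{L^2}\int_0^L\frac{ds}{\max(s,R)}+C\int_0^L\frac{ds}{\ell_s^2}\leq J+\frac CL+\frac{C\log(L/R)}{L^2}.$$

Next, for fixed $s,p,\xi$ we have $\tau_s(p+\xi/\ell_s)\to p^2$ and $\omega(p)\to1$. Fatou's lemma and~\eqref{eq:LHY} give $\liminf_{\delta\to0}\Lambda(r)\geq\kappa r^{5/2}$ for each $r$. The function $\Lambda(r)/r^2$ is nonnegative and nondecreasing. Applying the pointwise bound on a fine finite grid in $(0,1]$ thus yields the first inequality in~\eqref{eq:Lambda}.

For the second inequality we keep only $c_0\leq R|p|\leq2c_0$ and, in the convolution, $R|\xi|\leq c_0/2$. If $c_0$ is small, then $\omega(p)\geq1/2$ and $\tau_s(p+\xi)\leq CR^{-2}$ in this region. Moreover $\int_0^L\hat\psi(sp)^2ds/s\geq1/2$, and $G_s$ gives mass at least $1/2$ to these $\xi$ because $\ell_s\gg R$. By~\eqref{eq:BL}, $\Lambda(r)\geq cR^{-1}r^3/(R^{-2}+r)$.
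\end{proof}

\subsubsection*{\bfseries Step 4. The residual repulsion.}
The large term $16\pi^2Jr^2$ in~\eqref{eq:U} has to be compensated by the couplings $h_{\sigma\sigma'}$. With $Z_i=\sum_{j\neq i}h_{\sigma_i\sigma_j}w_R(x_i-x_j)\geq0$ we write
\begin{equation}\label{eq:hslide}
\sum_{i<j}h_{\sigma_i\sigma_j}w_R(x_i-x_j)=\frac4{\ell_*^3}\int_{\R^3}\sum_i\one_{B(z,\ell_*/2)}(x_i)\,Z_i\,dz .
\end{equation}
The integrand involves only the particles in $B=B(z,\ell_*)$. We fix which particles these are, call their number $n$, and abbreviate $r_\sigma=r_{\sigma,\ell_*}(z)$. Let
$$r'=\min(\bar r,C_1R^{-2}),\qquad D=C_0\,\frac\delta R\big(\bar r+\delta R^{-3}\big).$$
The constant $C_1$ will be chosen in Step~5. We take $C_0$ so large that $D$ bounds each term of $Z_i$, and also the average of $Z_i$ over the other positions in $B$. Four times the integrand in~\eqref{eq:hslide} is at least
$$F=\frac{4r'}{\bar r}\sum_i\one_{B(z,\ell_*/2)}(x_i)\min(Z_i,LD).$$

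Let us estimate the change in the last sum when one particle is inserted at a point $x$. Its own term is at most $LD$. Another term can change only if $|x_i-x|\leq2R$ and $Z_i<LD$, and it then increases by at most $C\delta^2R^{-4}$. We cover the ball of radius $2R$ around $x$ by $C$ sets of diameter $cR$. Two particles in the same set interact with a strength at least $c\delta^2R^{-4}$. Hence each set contains at most $1+CLDR^4\delta^{-2}$ particles with $Z_i<LD$, and the total change is at most $CLD$. We may therefore use Lemma~\ref{lem:average} with
$$c_F=CL\,\frac\delta R\big(r'+\delta R^{-3}\big),\qquad\cG=L^3\delta R^{-3}\geq2c_F .$$
By~\eqref{eq:small}, the resulting error per unit volume is
$$\frac{2c_F^2n}{\cG|B|}\leq\frac CL\,\bar r\big(Rr'^2+\delta^2R^{-5}\big)=\frac CLR\,\bar r\,r'^2+o(1)\bar r .$$

We now compute $\overline F$. For fixed $x_i$ and uniformly distributed $x_j\in B$, the variable $Z_i$ is a sum of independent terms with values in $[0,D]$, and its mean is at most $D$. Thus $e^{Z_i/D}$ has mean at most $e^2$, and $(Z_i-LD)_+$ has mean at most $De^{2-L}$. It follows that
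$$\frac{\overline F}{|B|}\geq\frac{r'}{\bar r}\bigg(\frac1{2\delta^2}\sum_{\sigma,\sigma'}h_{\sigma\sigma'}r_\sigma r_{\sigma'}-\frac{C\delta\bar r}{R\ell_*^3}-\frac{C\bar rDe^{-L}}\delta\bigg),$$
where the second term accounts for the absence of the pairs $i=j$. After multiplication by $r'/\bar r$, the last two terms are $o(1)\bar r$. Here we use~\eqref{eq:small} and the fact that $e^{-L}$ is smaller than any power of $\delta$.

Let $T_3(p)=\cG\min(1,\ell_*^2p^2)$. By~\eqref{eq:slide} and~\eqref{eq:hform}, we arrive at
\begin{multline}\label{eq:repulsion}
\sum_jT_3(p_j)+\sum_{i<j}h_{\sigma_i\sigma_j}w_R(x_i-x_j)\\
\geq\int_{\R^3}\bigg\{\frac{r'}{\bar r}\Big(\big(16\pi^2J-o(1)\big)\bar r^2-8\pi r_1r_2\Big)-\frac CLR\,\bar r\,r'^2\bigg\}dz-o(\delta N).
\end{multline}

\subsubsection*{\bfseries Step 5. The total energy density.}
We add~\eqref{eq:charge} and~\eqref{eq:repulsion}, and examine the integrand.

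Where $\bar r\geq C_1R^{-2}$, we use $J\geq c/R$ and the second bound in~\eqref{eq:U}. The integrand is at least
$$\big(cC_1-C-o(1)\big)R^{-3}\bar r,$$
with $c$ and $C$ independent of $C_1$. We fix $C_1$ large. This expression then exceeds $\bar e(r_1,r_2)$ for small $\delta$.

Where $\bar r\leq C_1R^{-2}$, we use the first bound in~\eqref{eq:U} and Lemma~\ref{lem:sum}. The terms $16\pi^2J\bar r^2$ cancel, and $L^{-1}R\bar r^3\leq CL^{-1}\Lambda(\bar r)$. The integrand is thus at least
$$\Big(\kappa\sqrt{\min(\bar r,1)}-o(1)\Big)\bar r^2-8\pi r_1r_2\geq\bar e(r_1,r_2)-o(1)\bar r .$$
For $\bar r\geq1$ we have used that the left side is positive, so that dividing it by $\bar r$ decreases it. Since $\int\bar r_{\ell_*}\leq C\delta N$, this gives the second term in~\eqref{eq:local}.

\subsubsection*{\bfseries Step 6. The remaining kinetic energy.}
To finish the proof we show that
\begin{equation}\label{eq:budget}
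p^2-T_1(p)-T_2(p)-T_3(p)\geq(1-o(1))\min(p^2,L^{-4}).
\end{equation}
Let $W=\omega+R/L$. We first claim that
\begin{equation}\label{eq:conv}
\omega(p)\int_{\R^3}\frac{|p+\xi|^2}{W(p+\xi)}\,G_s(\xi)\,d\xi\leq p^2+C\ell_s^{-2}.
\end{equation}
Fix $p$, and set $F(\xi)=W(p)/W(p+\xi)$ and $\eta=R/(\ell_s\sqrt{W(p)})$. By~\eqref{eq:ells},
$$\eta^2\leq L^{-3}\,\frac{R/L}{W(p)}=L^{-3}\Big(1-\frac{\omega(p)}{W(p)}\Big).$$
As $\omega=\hat\phi(R\,\cdot)^2$, we have $|\nabla W|\leq CR\sqrt W$ and $|\nabla^2W|\leq CR^2$. Since $\sqrt W$ is $CR$-Lipschitz and $RL\leq\ell_s^2$, we get $F(\xi)\leq C(1+\ell_s^2\xi^2)$. Hence
$$|\nabla F(0)|\leq C\eta\ell_s,\qquad|\nabla^2F(\xi)|\leq\frac{CR^2F(\xi)^2}{W(p)}\leq C\eta^2\ell_s^2(1+\ell_s^2\xi^2)^2 .$$
Taylor's formula and the evenness of $G_s$ now give
$$\int|p+\xi|^2F(\xi)G_s(\xi)\,d\xi\leq(1+C\eta^2)p^2+C\ell_s^{-2}.$$
Multiplying by $\omega(p)/W(p)\leq1-L^3\eta^2$ yields~\eqref{eq:conv}.

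Let $T_*(p)=\min(p^2,|p|/L^2)$ and
$$T_0(p)=p^2\int_0^L\frac s{L^2}\,\hat\psi(sp)^2\,\frac{ds}s+p^2\int_L^\infty\hat\psi(sp)^2\,\frac{ds}s\geq c\,T_*(p).$$
From~\eqref{eq:conv} and $\ell_s^2\geq L^4s$ we obtain
$$T_1(p)-p^2+T_0(p)\leq\frac C{L^4}\int_0^L\frac{\hat\psi(sp)^2}{s^2}\,ds\leq\frac C{L^4}\min(Lp^2,|p|)\leq\frac C{L^2}T_*(p).$$
We also have $\min(1,\ell^2p^2)\leq\min(\ell|p|,\ell^2p^2)$. With~\eqref{eq:Calderon}, \eqref{eq:ells} and~\eqref{eq:small}, this gives
$$T_2+T_3\leq CL^7\delta R^{-5/2}\,T_*=o(1)\,T_* .$$
The left side of~\eqref{eq:budget} is therefore at least $(1-o(1))T_0(p)$. For $|p|\leq L^{-3/2}$ we have $T_0(p)\geq(1-C/L)p^2$. For $|p|\geq L^{-3/2}$ we have $T_0(p)\geq cL^{-7/2}\geq L^{-4}$. This proves~\eqref{eq:budget}, and Proposition~\ref{prop:local} follows.\qed

\section{Energy of the droplet: proof of Theorem~\ref{thm:energy}}\label{sec:energy}

\subsubsection*{\bfseries Step 1. Measuring a few particles.}
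Let $N_1+N_2\leq N$, and let $\Psi$ be normalized with $\langle\Psi,H\Psi\rangle\leq\delta N$. By Proposition~\ref{prop:local},
\begin{equation}\label{eq:apriori}
\Big\langle\Psi,\Big(\sum_j\min(p_j^2,L^{-4})+\delta\Big\|\sum_jq_j\zeta_L(\cdot-x_j)\Big\|_{L^2}^2\Big)\Psi\Big\rangle\leq C\delta N .
\end{equation}
We draw the positions $(x_j)$ with law $|\Psi|^2$. Independently, we draw a set $I$ which contains each label with probability $1/L$, independently of the other labels. We write $\bE$ for the expectation and $\cO=(I,(x_i)_{i\in I})$ for the outcome of the measurement.

Freezing the variables $(x_i)_{i\in I}$ in $\Psi$ and normalizing, we obtain a wave function $\Psi_\cO$ for the other particles. For $j\notin I$, let $\gamma_j$ be the density matrix of particle $j$ in $\Psi_\cO$. With $\Pi=\one(|p|\leq L^{-2})$, we define the random operators
$$\gamma^\sigma=\sum_{j\notin I,\ \sigma_j=\sigma}\gamma_j,\qquad\tilde\gamma^\sigma=\Pi\gamma^\sigma\Pi,\qquad\gamma=\gamma^1+\gamma^2,\qquad\tilde\gamma=\tilde\gamma^1+\tilde\gamma^2 .$$
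We denote by $\rho_A(x)=A(x,x)$ the density of an operator $A$, and put $\tilde r=\delta\rho_{\tilde\gamma}$.

The mean of $\gamma$ is $1-1/L$ times the sum of the one-particle density matrices of $\Psi$. Hence
\begin{equation}\label{eq:kinetic}
\bE\Big[\Tr(p^2\tilde\gamma)+L^{-4}\Tr\big((1-\Pi)\gamma\big)\Big]\leq\Big\langle\Psi,\sum_j\min(p_j^2,L^{-4})\Psi\Big\rangle\leq C\delta N .
\end{equation}
By the Cauchy-Schwarz inequality, this implies
\begin{equation}\label{eq:smooth}
\bE\Tr|\gamma^\sigma-\tilde\gamma^\sigma|\leq CL^2\sqrt\delta\,N,\qquad\bE\|\nabla\rho_{\tilde\gamma^\sigma}\|_{L^1}\leq C\sqrt\delta\,N .
\end{equation}

\begin{lemma}[\textbf{From empirical to one-body densities}]\label{lem:transfer}\mbox{}\\
Let $G$ be a Lipschitz function on $[0,\infty)^2$ which satisfies~\eqref{eq:Lip}. For $\ell\in\{\ell_*,1\}$,
$$\Big\langle\Psi,\int_{\R^3}G(r_{1,\ell},r_{2,\ell})\ \Psi\Big\rangle=\bE\int_{\R^3}G(\nu_1\tilde r,\nu_2\tilde r)+o(\delta N).$$
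\end{lemma}

\begin{proof}
Call a random function \emph{negligible} if it is a sum $D_1+D_2$ with
$$\bE\big(\|D_1\|_{L^1}+\|D_2\|_{L^2}^2\big)=o(\delta N).$$
We have $|G(r)-G(r')|\leq C\min(1,|r|+|r'|)\,|r-r'|$ for $r,r'\in[0,\infty)^2$. All the densities in the statement have integral at most $\delta N$. By the Cauchy-Schwarz inequality, it suffices to show that $r_{\sigma,\ell}-\nu_\sigma\tilde r$ is negligible.

Let $r^I_{\sigma,\ell}$ be the contribution to $r_{\sigma,\ell}$ of the particles in $I$. Computing the variance with respect to $I$, we find
$$\bE\big\|r_{\sigma,\ell}-Lr^I_{\sigma,\ell}\big\|_{L^2}^2\leq L\delta^2\ell^{-3}N=o(\delta N).$$
The conditional expectation is the best approximation in $L^2$ by a function of $\cO$. Thus $r_{\sigma,\ell}$ differs by a negligible function from
$$\bE[r_{\sigma,\ell}\,|\,\cO]=r^I_{\sigma,\ell}+\delta\,\ell^{-3}\one_{B(0,\ell)}*\rho_{\gamma^\sigma}.$$
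The first term is negligible, because $\bE|I|\leq N/L$. By~\eqref{eq:smooth}, we may replace $\gamma^\sigma$ by $\tilde\gamma^\sigma$ and then remove any convolution on a scale at most $L$. Hence $r_{\sigma,\ell}-\delta\rho_{\tilde\gamma^\sigma}$ is negligible.

For the same reasons, $\delta(q\rho_{\tilde\gamma^1}-q^{-1}\rho_{\tilde\gamma^2})$ differs by a negligible function from
$$\bE\Big[\delta\sum_jq_j\zeta_L(\cdot-x_j)\,\Big|\,\cO\Big].$$
By~\eqref{eq:apriori}, the squared $L^2$ norm of this function has mean at most $C\delta^2N$, so it is negligible too. Finally, $\delta\rho_{\tilde\gamma^\sigma}-\nu_\sigma\tilde r$ is a constant multiple of $\delta(q\rho_{\tilde\gamma^1}-q^{-1}\rho_{\tilde\gamma^2})$.
\end{proof}

\subsubsection*{\bfseries Step 2. Lower bound.}
Let $m_\delta=\delta^{5/2}N$. We pass to the scale of the droplet by introducing the operator $\Gamma$ with kernel $\delta\,\tilde\gamma(x/\sqrt\delta,y/\sqrt\delta)$. It satisfies $\Tr\Gamma\leq m_\delta$. We define
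$$\cF(\Gamma)=\Tr(p^2\Gamma)+\int_{\R^3}e_{\rm tr}(\rho_\Gamma),\qquad e_{\rm tr}(r)=\bar e(\nu_1r,\nu_2r)=\begin{cases}\kappa r^{5/2}-br^2,&r\leq1,\\(\kappa-b)r,&r\geq1.\end{cases}$$
Proposition~\ref{prop:local}, the bound~\eqref{eq:kinetic} and Lemma~\ref{lem:transfer} give
\begin{equation}\label{eq:lower}
\delta^{3/2}\langle\Psi,H\Psi\rangle\geq\bE\,\cF(\Gamma)-o(m_\delta).
\end{equation}
Let $v=\min(1,\sqrt{\rho_\Gamma})$. We use the Hoffmann-Ostenhof inequality $\Tr(p^2\Gamma)\geq\|\nabla\sqrt{\rho_\Gamma}\|_{L^2}^2$ from~\cite{Hof}, and the fact that $E^\eGP$ is nonincreasing. They imply
\begin{equation}\label{eq:HO}
\cF(\Gamma)\geq\cE^\eGP(v)+(\kappa-b)\int_{\R^3}(\rho_\Gamma-1)_+\geq E^\eGP(m_\delta).
\end{equation}
This is the lower bound in~\eqref{eq:main}, uniformly in $N$.

\subsubsection*{\bfseries Step 3. A trial state.}
We adapt the construction of~\cite{Solovej}. Fix $0\leq u\in C_c^\infty(\R^3)$ with $u\neq0$. In this step and the next, constants may depend on $u$. Let
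$$V=\delta^{-3/2},\qquad r(x)=u(\sqrt\delta x)^2,\qquad\Phi=\sqrt{r/\delta},\qquad y(z,k)=8\pi r(z)\omega(k).$$
The function $r$ is supported in a set of volume $O(V)$. For $|k|\geq1/L$, let $n(z,k)$ be the minimizer over $n\geq0$ of
$$k^2n+y\big(n-\sqrt{n(n+1)}\big).$$
The minimum equals $-\cB(k^2,y)$, and
$$\sqrt{n(n+1)}=\frac y{2\sqrt{|k|^4+2k^2y}},\qquad n\leq C\min\big(|k|^{-1},\omega(k)^2|k|^{-4}\big).$$
We put $n=0$ for $|k|<1/L$. With the coherent states $\chi_{z,k}(x)=\chi_L(x-z)e^{ik\cdot x}$, we define the real operators
$$\gamma=\iint n(z,k)\,|\chi_{z,k}\rangle\langle\chi_{z,k}|\,dz\dk,\qquad\alpha=\sqrt{\gamma(1+\gamma)} .$$
The bound on $n$ implies
$$\|\gamma\|\leq CL,\qquad\rho_\gamma\leq C,\qquad\Tr\gamma\leq CV,\qquad\Tr(p^2\gamma)\leq CV/R .$$
Sobolev's inequality gives $w_R\leq CR^{-1}p^2$, and therefore
\begin{equation}\label{eq:quartic}
\cQ:=\iint w_R(x-x')\Big(\rho_\gamma(x)\rho_\gamma(x')+\gamma(x,x')^2+\alpha(x,x')^2\Big)dx\,dx'\leq CLR^{-2}V .
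\end{equation}

We work in the Fock space of the two species, with annihilation operators $a_1(x)$ and $a_2(x)$. We set
$$a_+=\sqrt{\nu_1}\,a_1+\sqrt{\nu_2}\,a_2,\qquad a_-=\sqrt{\nu_2}\,a_1-\sqrt{\nu_1}\,a_2 .$$
The charge density then reads
$$q\,a_1^*a_1-q^{-1}a_2^*a_2=a_+^*a_-+a_-^*a_++(q-q^{-1})\,a_-^*a_- .$$
Let $\Xi$ be the coherent state with wave function $\Phi$ for $a_+$, tensored with the squeezed vacuum for $a_-$ in which
$$\langle a_-^*(x)a_-(x')\rangle=\gamma(x,x'),\qquad\langle a_-(x)a_-(x')\rangle=-\alpha(x,x').$$

We compute its energy by Wick's theorem. The couplings $gq_iq_j$ contribute $\Tr\cK(\gamma-\alpha)+O(\delta\cQ)$, where $\cK=g\,\Phi\,\omega(p)\,\Phi$. For the couplings $h_{\sigma\sigma'}$, Young's inequality and~\eqref{eq:hform} bound the term of order four in $\Phi$ by $(16\pi^2J-b+o(1))\int r^2$. By the Cauchy-Schwarz inequality and~\eqref{eq:quartic}, the other terms are at most
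$$C\frac{\delta^2}R\Big(\delta^{-1}\sqrt{V\cQ}+\cQ\Big)=o(V).$$
Since $\delta\cQ=o(V)$ as well, we find
\begin{multline}\label{eq:Wick}
\langle\Xi,H\Xi\rangle\leq V\|\nabla u\|_{L^2}^2+(16\pi^2J-b)\int_{\R^3}r^2\\
+\Tr(p^2\gamma)+\Tr\cK(\gamma-\alpha)+o(V).
\end{multline}

The function $\sqrt{x(1+x)}$ is operator concave, and the coherent states resolve the identity. As in~\cite{Solovej}, Jensen's operator inequality gives
$$\alpha\geq\iint\sqrt{n(n+1)}\,|\chi_{z,k}\rangle\langle\chi_{z,k}|\,dz\dk .$$
We may use this in~\eqref{eq:Wick} because $\cK\geq0$. From $|\nabla\sqrt r|\leq C\sqrt\delta$ and $|\nabla\omega|\leq CR$ we get
$$\langle\chi_{z,k},\cK\chi_{z,k}\rangle=y(z,k)+O\big(L\sqrt\delta+R/L\big).$$
This error is multiplied by $\iint\sqrt{n(n+1)}\leq CV/R$, and the product is $o(V)$. Similarly, $\langle\chi_{z,k},p^2\chi_{z,k}\rangle=k^2+O(L^{-2})$, and $\cB(k^2,y)$ has integral $O(L^{-3}V)$ over $|k|<1/L$. Hence
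$$\Tr(p^2\gamma)+\Tr\cK(\gamma-\alpha)\leq-\iint\cB\big(k^2,y(z,k)\big)\,dz\dk+o(V).$$
Finally, since $y\leq8\pi r$,
$$16\pi^2Jr^2-\int\cB(k^2,y)\dk=\int\cL(k^2,y)\dk\leq\kappa r^{5/2}.$$
We have proved that
\begin{equation}\label{eq:trial}
\langle\Xi,H\Xi\rangle\leq\delta^{-3/2}\big(\cE^\eGP(u)+o(1)\big).
\end{equation}

\subsubsection*{\bfseries Step 4. Upper bound at fixed particle numbers.}
It suffices to consider sequences $(\delta,N)$ along which $m_\delta\to m\in[0,\infty]$. If $m=0$, the upper bound is just $E^{\rm Q}_\delta(N)\leq0$.

Suppose that $0<m<\infty$, and take $u$ with $\|u\|_{L^2}^2<m$. Let $\cN_\sigma$ be the number operator of species $\sigma$. Wick's theorem gives
$$\big\|\big(\cN_\sigma-\nu_\sigma\|\Phi\|_{L^2}^2\big)\Xi\big\|^2\leq C\|\Phi\|_{L^2}^2(1+\Tr\gamma)+C(1+\Tr\gamma)^2\leq C\delta N^2 .$$
Since $\|\Phi\|_{L^2}^2\leq(1-c)N$, the sectors in which $\cN_\sigma>\nu_\sigma N$ for some $\sigma$ contribute at most $C\delta N$ to the expectation of $\cN_1+\cN_2$. By~\eqref{eq:stability}, their contribution to the energy is at least $-C\delta^2N$. In all other sectors $H\geq E^{\rm Q}_\delta(N)$, by monotonicity, and $E^{\rm Q}_\delta(N)\leq0$. Thus
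$$E^{\rm Q}_\delta(N)\leq\langle\Xi,H\Xi\rangle+C\delta^2N .$$
We use~\eqref{eq:trial} and optimize over $u$ to obtain $\limsup\delta^{3/2}E^{\rm Q}_\delta(N)\leq E^\eGP(m)$.

If $m=\infty$, we fix $m'<\infty$ and let $N'=\lfloor m'\delta^{-5/2}\rfloor$. Subadditivity gives $E^{\rm Q}_\delta(N)\leq\lfloor N/N'\rfloor E^{\rm Q}_\delta(N')$. Hence
$$\limsup\frac{E^{\rm Q}_\delta(N)}{\delta N}\leq\frac{E^\eGP(m')}{m'},$$
and the right side tends to $e_\infty$ as $m'\to\infty$. In view of Lemma~\ref{lem:eGP}(i), this proves~\eqref{eq:main}. The limit in~\eqref{eq:bulk} exists by subadditivity, and its expansion follows from~\eqref{eq:main}. The proof of Theorem~\ref{thm:energy} is complete.\qed

\section{Condensation and saturation: proof of Theorem~\ref{thm:states}}\label{sec:states}

We apply Steps 1 and 2 of Section~\ref{sec:energy} to the given states $\Psi$, and keep the notation of these steps. By~\eqref{eq:main} and~\eqref{eq:lower},
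\begin{equation}\label{eq:defect}
\bE\big[\cF(\Gamma)-E^\eGP(m_\delta)\big]=o(m_\delta).
\end{equation}
The random variable in brackets is nonnegative by~\eqref{eq:HO}.

\subsubsection*{\bfseries Step 1. Finite droplets.}
Let $m<\infty$. By~\eqref{eq:defect} and Lemma~\ref{lem:eGP}(ii), the trace distance from $\Gamma$ to $\{|u\rangle\langle u|:u\in\cM_m\}$ tends to zero in probability. It is bounded, so it also tends to zero in mean. We choose an almost optimal $u=u(\cO)$ in a countable dense subset of $\cM_m$, in a measurable way, and call its law $\mu_\delta$. Returning to the original scale and using~\eqref{eq:smooth}, we get
\begin{equation}\label{eq:depletion}
\bE\sum_{j\notin I}\big(1-\langle u_\delta,\gamma_ju_\delta\rangle\big)=o(N).
\end{equation}

Now pick a set $S$ of $k_1$ labels of the first species and $k_2$ of the second, uniformly and independently of everything else. It meets $I$ with probability at most $k/L$. On the event $S\cap I=\emptyset$, let $\gamma_S$ be the density matrix in $\Psi_\cO$ of the particles in $S$. By the symmetry of $\Psi$, the mean of $\gamma_S$ conditioned on this event is $\gamma_\Psi^{(k_1,k_2)}$. Furthermore,
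$$\Tr\big|\gamma_S-|u_\delta^{\otimes k}\rangle\langle u_\delta^{\otimes k}|\big|\leq2\Big(1-\langle u_\delta^{\otimes k},\gamma_Su_\delta^{\otimes k}\rangle\Big)^{1/2}\leq2\Big(\sum_{j\in S}\big(1-\langle u_\delta,\gamma_ju_\delta\rangle\big)\Big)^{1/2}.$$
The mean of the right side tends to zero by~\eqref{eq:depletion}, which proves~\eqref{eq:BEC}.

\subsubsection*{\bfseries Step 2. Large droplets.}
Let $m=\infty$. We apply Lemma~\ref{lem:transfer} with $\ell=1$ and $G(r_1,r_2)=e_{\rm tr}(r_1+r_2)$. Together with~\eqref{eq:defect}, it gives
$$\Big\langle\Psi,\int_{\R^3}e_{\rm tr}\big(\delta n(z)\big)\,dz\ \Psi\Big\rangle\leq\delta^{-3/2}\,\bE\,\cF(\Gamma)+o(\delta N)=\big(e_\infty+o(1)\big)\delta N .$$
On the other hand, $\int n(z)\,dz=N+O(1)$. Since $r_\infty<1$, there is $c_\eps>0$ such that
$$e_{\rm tr}(r)-e_\infty r\geq c_\eps\,r\,\one(|r-r_\infty|>\eps)\qquad\text{for all }r\geq0 .$$
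This yields~\eqref{eq:saturation} and ends the proof of Theorem~\ref{thm:states}.\qed

\appendix
\section{The extended Gross-Pitaevskii functional}\label{app}

The following facts are standard for wave functions. We include the argument because we need them for density matrices.

\begin{lemma}[\textbf{Critical mass and compactness}]\label{lem:eGP}\mbox{}\\
{\rm (i)} The function $E^\eGP(m)/m$ is continuous and nonincreasing, and tends to $e_\infty$ as $m\to\infty$. It vanishes exactly on an interval $(0,m_*]$ with $0<m_*<\infty$.

\smallskip\noindent
{\rm (ii)} Let $m_*<m<\infty$. Then $\cM_m\neq\emptyset$. If $\Gamma_n\geq0$ are operators with $\limsup\Tr\Gamma_n\leq m$ and $\cF(\Gamma_n)\to E^\eGP(m)$, then
$$\inf_{u\in\cM_m}\Tr\big|\Gamma_n-|u\rangle\langle u|\big|\to0 .$$
\end{lemma}

\begin{proof}
Let $e(r)=\kappa r^{5/2}-br^2$. A dilation shows that
$$\frac{E^\eGP(m)}m=\inf_{\|v\|_{L^2}=1}\Big\{m^{-2/3}\|\nabla v\|_{L^2}^2+\int_{\R^3}e(|v|^2)\Big\}.$$
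This is a concave nondecreasing function of $m^{-2/3}$, with values in $[e_\infty,0]$. Testing with smoothed indicator functions of height $\sqrt{r_\infty}$ gives the limit $e_\infty$. The infimum vanishes for small $m$, because $e(r)\geq-Cr^{5/3}$ and $\int|v|^{10/3}\leq C\|\nabla v\|_{L^2}^2$. This proves (i).

By concavity, $E^\eGP(m)/m$ is strictly decreasing for $m\geq m_*$. Hence, for $m>m_*$,
$$E^\eGP(m)<E^\eGP(m')+E^\eGP(m-m')\qquad\text{for all }0<m'<m .$$
Minimizing sequences are bounded in $H^1$, since $e(r)\geq e_\infty r$. By the concentration-compactness principle~\cite{Lions}, they are precompact in $H^1$ up to translations. In particular $\cM_m\neq\emptyset$.

Now let $v_n=\min(1,\sqrt{\rho_{\Gamma_n}})$. By~\eqref{eq:HO} and the strict monotonicity of $E^\eGP$, we have $\|v_n\|_{L^2}^2\to m$ and $\cE^\eGP(v_n)\to E^\eGP(m)$. We also have
$$\int_{\R^3}(\rho_{\Gamma_n}-1)_+\to0,\qquad\Tr(p^2\Gamma_n)-\|\nabla v_n\|_{L^2}^2\to0 .$$
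After translating and passing to a subsequence, $v_n\to u\in\cM_m$ in $H^1$, with $u\leq1$. It follows that $\rho_{\Gamma_n}\to u^2$ in $L^1$ and that $\Tr(p^2\Gamma_n)\to\|\nabla u\|_{L^2}^2$.

The minimizer solves $h_uu=\lambda u$, where $h_u=-\Delta+e'(u^2)$. Pohozaev's identity gives $\lambda m=E^\eGP(m)-\frac23\|\nabla u\|_{L^2}^2<0$. The potential $e'(u^2)$ is in $L^2\cap L^\infty$, so the essential spectrum of $h_u$ is $[0,\infty)$. As $u\geq0$, the eigenvalue $\lambda$ is the lowest one, and it is simple and isolated. The above limits show that $\Tr\big((h_u-\lambda)\Gamma_n\big)\to0$. Thus the trace of $\Gamma_n$ on $\{u\}^\perp$ tends to zero. Since $\Tr\Gamma_n\to m$, we conclude that $\Gamma_n\to|u\rangle\langle u|$ in trace norm.
\end{proof}

\end{document}
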